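\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lev}{\mathfrak l}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
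\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}

\begin{document}

\title{\Large\bf Quantization of the shift of argument subalgebras\\ in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Feigin, Frenkel and Toledano Laredo conjectured that the quantum shift of argument
subalgebra of $\U(\g)$ has the Mishchenko--Fomenko subalgebra as its associated graded
algebra, for every simple Lie algebra $\g$ and every $\mu\in\g^*$. This was known for all
$\mu$ in types $A$ and $C$. We prove the conjecture in full and show that the two algebras
are isomorphic. The proof compares characteristic polynomials with opers at an irregular
singular point, using periods of simple singularities.
\end{abstract}

\section{Introduction}

\paragraph{Shift of argument subalgebras.}
Let $\g$ be a complex simple Lie algebra of rank $n$, identified with $\g^*$ by an invariant
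form. Choose homogeneous generators $H_1,\dots,H_n$ of $\Sr(\g)^\g$ of degrees
$d_1\leqslant\dots\leqslant d_n$. For $\mu\in\g$ write
\[
H_i(\mu-s\nu)=H_i(\mu)+\sum_{m=1}^{d_i}H_{i,m}(\nu)\,s^m,\qquad \nu\in\g .
\]
The polynomials $H_{i,m}$ generate the {\em shift of argument subalgebra}
$\overline\Ac_\mu\subset\Sr(\g)$ of Mishchenko and Fomenko~\cite{MF}. It is Poisson
commutative.

\paragraph{The quantization problem.}
Vinberg~\cite{V} asked for a commutative subalgebra of $\U(\g)$ with associated graded
algebra $\overline\Ac_\mu$. A candidate comes from the {\em Feigin--Frenkel center}
$\z(\wh\g)\subset\U(t^{-1}\g[t^{-1}])$, the commutative algebra of $\g[t]$-invariants in the
vacuum module at the critical level. Its image under the homomorphism
\[
\varrho_{\mu,z}:\ Xt^r\mapsto Xz^r+\delta_{r,-1}\,\mu(X),\qquad z\neq0,
\]
is a subalgebra $\Ac_\mu\subset\U(\g)$ independent of $z$.

The equality $\gr\Ac_\mu=\overline\Ac_\mu$ was proved by Rybnikov~\cite{R} for regular
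semisimple $\mu$, and by Feigin, Frenkel and Toledano Laredo for regular $\mu$. The latter
authors conjectured it for all $\mu$ \cite[Conjecture~1]{FFT}. Futorny and Molev~\cite{FM}
proved the conjecture in type $A$. Molev and Yakimova~\cite{MY} found sufficient conditions
on $\mu$ which settle type $C$, and singular semisimple elements were treated in
\cite{HKRW}. These arguments concern cases in which $\overline\Ac_\mu$ is a polynomial
algebra. In general one must also lift nonlinear relations between the generators.

\paragraph{Relations in $\Ac_\mu$.}
We show that $\Ac_\mu$ has generators which satisfy exactly the classical relations.

\begin{mthm}
For every simple Lie algebra $\g$ and every $\mu\in\g^*$ we have
$\gr\Ac_\mu=\overline\Ac_\mu$. Moreover, there is an algebra isomorphism
$\theta:\overline\Ac_\mu\to\Ac_\mu$ such that every nonzero homogeneous
$f\in\overline\Ac_\mu$ is the symbol of $\theta(f)$.
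\end{mthm}

The classical relations express the shape of the Puiseux expansions of the eigenvalues of
$\mu-s\nu$ at $s=0$. This shape is governed by an element $w$ of the Weyl group. Here we
rely on the work of Kazhdan and Lusztig~\cite{KL}, Goresky, Kottwitz and
MacPherson~\cite{GKM} and Yun~\cite{Y}. In Sec.~\ref{sec:rel} we show that the oper formed by
the quantum generators has formal eigenvalues of the same shape. The other ingredient is a
polynomial change of variables, depending on $w$, which turns the classical condition into
the quantum one (Theorem~\ref{thm:Q}). It is constructed in Secs.~\ref{sec:per}
and~\ref{sec:Q}. In the exceptional types this involves a finite check, carried out in
Lemma~\ref{lem:table}.

Several ideas are borrowed. Writing higher WKB terms as derivatives of classical periods is
familiar from quantum curves; see e.g.~\cite{ACDKV}. We reduce poles as Griffiths does, and
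the rescalings of Sec.~\ref{sec:Q} follow the pattern of Tate's algorithm. The subalgebra
$\kk'$ of Sec.~\ref{sec:rel} is modelled on the half-depth subgroups of~\cite{Yu}.

\section{Generators of $\z(\wh\g)$ and opers}\label{sec:op}

We multiply Lie brackets by a variable $\hbar$, and the critical cocycle by $\hbar^2$. Thus
the vacuum module is $V=\U_\hbar(t^{-1}\g[t^{-1}])$. Let $\h$ be a Cartan subalgebra, $W$ the
Weyl group and $\chi=(H_1,\dots,H_n)$. Let $\Phi$ be the root system of the Langlands dual Lie
algebra, regarded as a set of linear forms on $\h$.

By the Feigin--Frenkel theorem, the center of $V$ is freely generated over $\CC[\hbar]$ by
vectors $S_1,\dots,S_n$ and their derivatives. The Harish-Chandra projection identifies it with
the classical $\Wc$-algebra $\Wc(\Phi)\subset\CC[\hbar][\la,\di\la,\dots]$, $\la\in\h$,
embedded by the Miura map. We use the following standard properties; see \cite{DS} and
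\cite[Ch.~8]{F}.
\begin{enumerate}
\item[(M1)] $S_i(\la)=H_i(\la)+O(\hbar)$ is homogeneous of degree $d_i$ in $(\la,\hbar)$, and
its terms with $\hbar^k$ contain $k$ derivatives. In rank one, with a suitable sign of $\hbar$,
$S=\al^2-2\hbar\,\di\al$, where $\al=\al(\la)$.
\item[(M2)] For a standard Levi subsystem $\Phi'$, the algebra $\Wc(\Phi)$ lies in the
differential algebra generated by $\Wc(\Phi')$ and the component of $\la$ orthogonal to $\Phi'$.
\item[(M3)] The Miura map is Poisson. That is, for $S\in\Wc(\Phi)$ and an auxiliary function
$\vp$, the evolutionary derivation $\la\mapsto\di\,\delta(\vp S)/\delta\la$ preserves
$\Wc(\Phi)[\vp,\di\vp,\dots]$.
\item[(M4)] The Miura map commutes with diagram automorphisms. On fixed points it is the Miura
map of the fixed subalgebra.
\end{enumerate}

An {\em oper} over a differential algebra is a tuple $\si$ of values of the $S_i$. Suppose that
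$\si\equiv\chi(\la_0)$ modulo a topologically nilpotent differential ideal containing $\hbar$.
If all $\al(\la_0)$ are invertible, then the equation $S(\la)=\si$ has a unique solution
$\la^\si\equiv\la_0$, the {\em Miura lift}. If we only know that $\al(\la_0)$ is invertible for
$\al\notin\Phi'$, then (M2) still determines a $\Phi'$-oper and a component orthogonal to
$\Phi'$, since $\h/W'\to\h/W$ is \'etale there. We call this the {\em Levi restriction}.

The coefficient of $\hbar$ in $S_i$ differs from
$-\frac12\sum_{\al>0}(\di_{\al^\vee}H_i)\,\di\al/\al$ by a polynomial one-form on $\h$. By (M1)
and (M2) this form is $W$-invariant. By Solomon's theorem it can be removed by changing the
$S_i$, and we do so. The Miura lift $\sum\hbar^k\la_k$ of $\chi(\la_0)$ then has
\begin{equation}\label{la1}
\la_1=\tfrac12\sum_{\al>0}\al^\vee\,\di\log\al(\la_0).
\end{equation}
If $\al$ is simple and $\la,\wt\la$ are the Miura lifts of one oper at $\la_0$ and $s_\al\la_0$,
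then the rank one formula gives
\begin{equation}\label{ric}
\wt\la=s_\al\la+\hbar\,\al^\vee\,\di\log\al(\la-\wt\la).
\end{equation}

\begin{lem}\label{lem:bar}
For $k\geqslant2$ the term $\la_k$ is equal, up to a total derivative, to a $W$-equivariant
function $\bar\la_k$ such that for every root $\al$ the component of $\bar\la_k$ in $\ker\al$ has
no pole along $\al=0$. Here $\bar\la_k$ is regarded as a function of $\la_0$ and the $\di^jH_i$,
$j\geqslant1$.
\end{lem}

\begin{proof}
Since $\la_k$ has degree $1-k$, Euler's identity lets us take
$\bar\la_k=(1-k)^{-1}\sum_id_iH_i\,\delta\la_k/\delta H_i$. Variational derivatives kill total
derivatives, so $\bar\la_k$ is equivariant by \eqref{ric}. For simple $\al$ the assertion about
poles follows from the Levi restriction to $\{\pm\al\}$. Equivariance gives it for all roots.
\end{proof}

From now on $s=z^{-1}$ and $\di=d/dz$. Put $\Kc=\CC((s^{1/N}))$ with $N$ sufficiently divisible.
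Let $\Oc$ be its valuation ring, and let $\tau$ be the automorphism
$s^r\mapsto e^{2\pi ir}s^r$. We write $O(s^r)$ for terms of order at least $r$. For $w\in W$ set
\[
\h_w^+=\{\la\in\h\otimes\Kc\mid \tau\la=w\la,\ \ord\la>0\}.
\]
Following \cite{Y}, we call $\la_0\in\h_w^+$ {\em shallow} if each $r_\al=\ord\al(\la_0)$ is as
small as possible. Roots are rational, so $r_\al=1/m$, where $m$ is the largest order of an
eigenvalue of $w$ on whose eigenspace $\al$ is nonzero. The sets
$\Phi_{>r}=\{\al\mid r_\al>r\}$ form a chain of Levi subsystems. We always conjugate $w$ so that
they are standard.

\begin{thm}\label{thm:Q}
For every $w\in W$ there is a transformation $Q(\si)=\si+\sum_{k\geqslant1}\hbar^kQ_k(\si)$ with
the following properties.
\begin{enumerate}
\item[$i)$] The $i$-th component of $Q_k$ is a differential polynomial with coefficients in
$\CC[s]$. It has degree $d_i-k$, where the $j$-th component of $\si$ has degree $d_j$. It has
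weight $k$, where $\di$ and $s$ have weight one.
\item[$ii)$] For every shallow $\la_0\in\h_w^+$ the Miura lift of $Q(\chi(\la_0))$ is
$\la_0+O(s)$.
\end{enumerate}
\end{thm}

The statement does not depend on the choice of the $S_i$. It is proved in the next two sections.

\section{Periods of simple singularities}\label{sec:per}

By a {\em family} we mean a polynomial $F(x,y)$ whose coefficients are holomorphic on a germ
$B\times Z$. It is considered near a simple singular point of the curve $F=0$, and it is assumed
to be versal with respect to the coordinates $b_i$ of $B$. In this section $\Phi$ is the $ADE$
type of the singular point. The germ $Z$ carries a vector field; in practice its coordinates are
$z$ (or $s$) and some constants. The vector field extends to a derivation $\di$ of
$\Jc=\Oc_{B\times Z}[\di b_i,\di^2b_i,\dots]$.

A {\em density of order $\leqslant j$} is an expression $\eta=\vp F^{-j-1/2}$, where $\vp$ is
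holomorphic in $x$, $y$ and the parameters, and polynomial in the $\di^lb_i$. Its {\em period}
$\oint\eta$ is the $\h$-valued function whose value on a root is the integral of
$\eta\,dx\wedge dy$ over the corresponding vanishing cycle of the surface $v^2=F$. For $j>0$ the
integral is defined by differentiating with respect to a constant added to $F$. Periods commute
with $\di$ and vanish on derivatives in $x$ and $y$. We recall two facts \cite{AGV,L,Sl}.
\begin{enumerate}
\item[(P1)] Put $\la_0=\oint F^{-1/2}$. The map $\chi(\la_0):B\times Z\to\h/W$ is holomorphic and
submersive along $B$. For the quasi-homogeneous miniversal family it is a graded isomorphism. The
singular points of a nearby curve correspond, with their types, to the components of the root
subsystem vanishing on $\la_0$.
\item[(P2)] Periods belong to the space $\Mc$ of $W$-equivariant $\h$-valued functions on
$(B\times Z)\times_{\h/W}\h$ which have poles only on the walls and are polynomial in the
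$\di^lb_i$. Near a node with critical value $u$, the period of $\vp F^{-j-1/2}$ over the vanishing
cycle is $u^{1/2-j}$ times a holomorphic function. At $u=0$ this function is a unit times the value
of $\vp$ at the node.
\end{enumerate}
Hence the periods of order $\leqslant1$ form the module
$\Tc=\bigoplus_i\Jc\,\di\la_0/\di H_i$ of elements of $\Mc$ with at most simple poles. By a
theorem of Abe and Terao \cite[Theorem~1.2]{AT}, the elements of $\Mc$ whose component in each
$\ker\al$ is regular along $\al=0$ are spanned by the derivatives of $\Tc$ with respect to $H_n$.
So all of them are periods.

Let $\si=\chi(\la_0)+\sum_{k\geqslant1}\hbar^k\si_k$ be an oper over $\Jc[[\hbar]]$. Substitute
$\si$ for $(H_1,\dots,H_n)$ in $\la_0+\sum_{k\geqslant2}\hbar^k\bar\la_k$, and let $[\si]$ be the
class of the result in $(\Mc/\di\Mc)[[\hbar]]$. This is the Miura lift modulo total derivatives,
so it is compatible with Levi restriction. Its coefficients $[\si]_k$ are periods by
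Lemma~\ref{lem:bar}. By changing $\si_k$ we can add any element of $\Tc$ to $[\si]_k$. We say that
$\si$ {\em realizes} a series of densities $\om=F^{-1/2}+\sum\hbar^k\om_k$ if $[\si]=\oint\om$.

\begin{lem}\label{lem:uni}
If $[\si]\equiv[\si']\bmod\hbar^k$, then there is an oper $\si''\equiv\si'\bmod\hbar^k$ with
$[\si'']=[\si]$ and
\[
\la^{\si''}=\la^\si+\hbar\,\di\Psi(\la^\si).
\]
Here $\Psi$ is a series in $\hbar$ whose coefficients are differential polynomials in $\la$ over
$\Jc$. In particular, $[\si]_k-[\si']_k\in\Tc+\di\Mc$.
\end{lem}

\begin{proof}
Suppose that $\si$ and $\si'$ first differ at $\hbar^j$, $j<k$. The difference, as an element of
$\Tc$, equals $\di\psi$ with $\psi\in\Mc$. The derivation $\di$ raises the order of a pole along a
wall by two, so $\psi$ has no poles. Therefore $\psi=\sum\vp_i\operatorname{grad}H_i$ with
$\vp_i\in\Jc$. Apply the exponential of the derivation
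$\la\mapsto\hbar^j\di\sum\delta(\vp_iS_i)/\delta\la$, treating the $\vp_i$ as auxiliary functions.
By (M3) it takes $\si$ to an oper over $\Jc[[\hbar]]$. This oper agrees with $\si'$ modulo
$\hbar^{j+1}$, and its Miura lift has the stated form. Now iterate.
\end{proof}

A {\em divergence} is a sum of derivatives of densities in $x$, $y$ and $z$. At a node, the
{\em order} of a class in $\Mc/(\Tc+\di\Mc)$ is the least order of a density representing it.

\begin{lem}\label{lem:pole}
Let $\eta=\vp F^{-j-1/2}$ with $j\geqslant2$, and let $\mathfrak a$ be the ideal
$(F,F_x,F_y,\di F)$. If $\vp\in\mathfrak a$, then $\eta$ has order $<j$ modulo divergences.
Otherwise the class of $\oint\eta$ has order exactly $j$ at a generic node of the family.
\end{lem}

\begin{proof}
The first assertion is integration by parts. By versality, $F=F_x=F_y=0$ defines a smooth germ
whose generic points are nodes. Also $\di F$ has degree one in the $\di b_i$, with an invertible
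coefficient. So $\mathfrak a$ is prime. If the class has order $<j$ at a node, then the leading term
of the period is that of a total derivative. It is thus divisible by $\di u$, which is the value of
$\di F$ at the node. By (P2), $\vp$ vanishes on an open subset of the zero set of $\mathfrak a$,
whence $\vp\in\mathfrak a$.
\end{proof}

\begin{cor}\label{cor:real}
If a series $\om$ can be realized modulo $\hbar^k$ at the generic nodes of a family
$(k\leqslant\infty)$, then it can be so realized on the family. If $\om_1=0$, we may take
$\si_1=0$. The realization can be chosen equivariant under any compact group of symmetries of the
data.
\end{cor}

\begin{proof}
Let $\si$ realize $\om$ modulo $\hbar^j$, $j<k$. Then $[\si]_j-\oint\om_j$ is a period. At generic
nodes it lies in $\Tc+\di\Mc$, by Levi restriction and Lemma~\ref{lem:uni}. By Lemma~\ref{lem:pole}
it lies in $\Tc+\di\Mc$ on the whole family, so we can correct $\si_j$. The possible values of $\si_j$
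form an affine space, in which we can average.
\end{proof}

Call $\vp F^{-j-1/2}$ {\em universal} if $\vp$ is a polynomial in $F$ and its partial derivatives in
$x,y,z$. Say that it has {\em type $k$} if $\vp$ has degree $j+k/2$ and each monomial contains $k$
derivatives in each of the three variables. The group ${\rm SL}_3$ acts rationally on universal
densities through linear changes of $(x,y,z)$.

\begin{prop}\label{prop:om}
There are ${\rm SL}_3$-invariant universal densities $\om_k$ of type $k$, equal to zero for odd $k$,
such that $\om=F^{-1/2}+\sum\hbar^k\om_k$ can be realized on every family.
\end{prop}

\begin{proof}
Suppose that $\om_1,\dots,\om_{k-1}$ have been found. Let $B$ be the space of all polynomials of a
large bounded degree. At each simple singular point choose a realization $\si$ modulo $\hbar^k$. By
Lemma~\ref{lem:uni} the class $D$ of $[\si]_k$ modulo $\Tc+\di\Mc$ does not depend on the choice. Its
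order at the nodes is bounded, say by $j\geqslant2$.

By Lemma~\ref{lem:pole}, near every node and every cusp $D$ is represented by a density
$\vp F^{-j-1/2}$, and the restriction of $\vp$ to the zero set of $\mathfrak a$ is unique. These
restrictions glue. The other singular points have codimension two in this zero set, so the resulting
function extends to all of it by Hartogs' theorem. By translation invariance it depends only on the
Taylor coefficients of $F,\di F,\dots$ at the singular point.

Rescaling $x$, $y$ and $F$ multiplies $\la_0$ by a constant $c$, and by (M1) it multiplies $D$ by
$c^{1-k}$. Rescaling $z$ shows that $D$ contains $k$ derivatives in $z$. So our function is
homogeneous, hence polynomial, and it defines a universal density of type $k$. It vanishes for odd
$k$. By uniqueness it does not depend on the degree bound. Subtract its period from $D$ and repeat
with $j-1$. In this way we obtain a universal $\om_k$ of type $k$ representing $D$ at all nodes.

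Let $g\in{\rm SL}_3$ preserve the function $z$. It preserves $\om_1,\dots,\om_{k-1}$, so it takes
realizations modulo $\hbar^k$ to such realizations, depending on $z$. Therefore it preserves $D$. By
Lemma~\ref{lem:pole} it fixes the class of $\om_k$ modulo universal divergences and universal
densities of order $\leqslant1$. These elements $g$ include a maximal unipotent subgroup. So the class
is a highest vector of weight zero in a rational ${\rm SL}_3$-module, and it is invariant. Replace
$\om_k$ by its projection to the invariants and apply Corollary~\ref{cor:real}.
\end{proof}

We will also need one nonlinear change of variables. Let $(F^{ij})$ be the adjugate of the Hessian
matrix of $F$ in $(x,y)$. With indices running over $x,y$, set
\[
F^c=F+c\,\hbar^4z^{-4}\sum F_{ijkl}\,F^{ij}F^{kl},\qquad \om^c(F)=\om(F^c).
\]

\begin{lem}\label{lem:quad}
There are constants $c,c'$ with the following property. For constant $\kappa$ put
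$\wt F(x,y)=F(x,y-\kappa x^2)$. Then $\oint\om^c(F)=\oint\om(F^\sharp)$ modulo $\di\Mc$, where
$F^\sharp=\wt F+\sum_{k\geqslant2}\hbar^k\vp_k$ and the $\vp_k$ are universal polynomials in $\kappa$,
$z^{-1}$, $\wt F$ and its derivatives. If $\wt F=Cz^2y^2+O(z)$ as $z\to\infty$, with $C$ constant, then
\[
F^\sharp=Cz^2\,(y+c'\hbar^2C\kappa)^2+O(z).
\]
\end{lem}

\begin{proof}
Rewrite $\om^c(F)$ in terms of $\wt F$. At every point the substitution is the same up to unimodular
affine maps, so the result does not contain $x$ or $y$ explicitly. Both this series and
$\om(F^\sharp)$ can be realized. Suppose that they agree modulo $\hbar^k$ and divergences. By
Lemmas~\ref{lem:uni} and~\ref{lem:pole}, their next terms differ by a density of order $\leqslant1$
modulo divergences. This difference is absorbed by the choice of $\vp_k$.

All of this respects rescalings. Thus $\vp_k$ has degree $1+k/2$ in $\wt F$ and weight $k$ in $\di$
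and $z^{-1}$. A monomial containing $\kappa^l$ has $k-2l$ derivatives in $x$ and $k+l$ derivatives in
$y$. For $\wt F=Cz^2y^2+O(z)$ it follows that $\vp_k(\wt F)=\vp_k(Cz^2y^2)+O(z)$, and that
\[
F^\sharp=Cz^2\big(y^2+2c'\hbar^2C\kappa y+c''\hbar^4C^2\kappa^2\big)+O(z).
\]
The term added in $F^c$ contributes $96c$ to $c''$ and nothing to $c'$. Choose $c$ so that
$c''=c'^{\,2}$.
\end{proof}

We fix this $c$. The series $\om^c$ can be realized wherever $z\ne0$, and it behaves under rescalings
as $\om$ does. It is invariant under the substitutions
\begin{equation}\label{aff}
(x,y)\mapsto A(x,y)+v_0+zv_1,\qquad A\in{\rm SL}_2,\quad v_0,v_1\in\CC^2 .
\end{equation}

\section{Proof of Theorem~\ref{thm:Q}}\label{sec:Q}

\paragraph{Construction of $Q$.}
We use the following miniversal families, with bases identified with $\h/W$ by (P1).
\[
\begin{array}{c|c|c|c}
&\text{principal part}&\text{lower monomials}&\text{weights of }(x,y)\\ \hline
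A_n&x^{n+1}+y^2&x^i\ \ (i<n)&(1,\frac{n+1}2)\\
D_n&x^{n-1}+xy^2&y,\ x^i\ \ (i\leqslant n-2)&(2,n-2)\\
E_6&x^4+y^3&x^i,\ x^iy\ \ (i\leqslant2)&(3,4)\\
E_7&x^3y+y^3&y,\ xy,\ x^i\ \ (i\leqslant4)&(4,6)\\
E_8&x^5+y^3&x^i,\ x^iy\ \ (i\leqslant3)&(6,10)
\end{array}
\]
By (M4), the types $C_n$, $B_n$, $F_4$ are treated inside $A_{2n-1}$, $D_{n+1}$, $E_6$. They correspond
to the polynomials which are even in $x$, $y$, $x$, respectively. In these cases $\Phi_{>r}$ will denote
the subsystem of the simply laced system. Type $G_2$ is dealt with after Lemma~\ref{lem:small}.

Given integers $p_0,q_0$, put
\[
F^{\rm tw}=z^{2(p_0+q_0)}F(z^{-p_0}x,z^{-q_0}y).
\]
This does not change $\la_0$. In the original variables the densities $\om^c(F^{\rm tw})$ are
polynomial in $s$, and they can be realized at the nodes with $s\ne0$. Apply Corollary~\ref{cor:real}
with $Z$ the germ at $s=0$. We get a realization $Q$ with $Q_1=0$. We choose it homogeneous for both
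degree and weight, and equivariant for the folding involution. Then $Q$ satisfies $i)$. We will choose
$(p_0,q_0)$ so that $ii)$ holds.

Let $\sum\hbar^k\la_k$ now be the Miura lift of $Q(\chi(\la_0))$. Each coefficient of $\la_k$ in $s$ is
a regular function of finitely many coefficients of the shallow element $\la_0$. So we may assume that
$\la_0$ converges. Let $F$ be the corresponding polynomial, with coefficients in $\CC\{s\}$. By
\eqref{la1} we have $\la_1=O(s)$. We fix $k\geqslant2$, assume that $\la_j=O(s)$ for $0<j<k$, and prove
that $\la_k=O(s)$.

\paragraph{Scales.}
Say that $F$ is {\em bounded at the scale} $(p,q,r)$ if $s^{-2(p+q-r)}F(s^px,s^qy)$ has a limit at
$s=0$. We call the limit the {\em face}. In this case set
\[
F^{[r]}(x,y,z)=s^{2(p_0+q_0-p-q+r)}\,F^{\rm tw}(s^{p-p_0}x,\ s^{q-q_0}y,\ z/s).
\]
In this formula $s$ is a constant parameter and the new variable $z$ is close to $1$. The old derivation
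becomes $s\,d/dz$, and the old functions are recovered at $z=1$. The polynomial $F^{[r]}$ is holomorphic
in $(s^{1/N},z)$ and equals the face at $(0,1)$.

Take a realization of $\om^c$ near the face and evaluate it on $F^{[r]}$. Replace $\hbar$ by
$\hbar s^{1-r}$, and multiply the component of degree $d$ by $s^{dr}$. We call the result an {\em oper at
the scale $r$}. In its component of degree $d$,
\begin{equation}\label{est}
\text{the coefficient of }\hbar^j\text{ is }O\big(s^{dr+j(1-r)}\big).
\end{equation}
Let $m$ be the largest order of an eigenvalue of $w$. By homogeneity, $Q(\chi(\la_0))$ is an oper at the
initial scale, where $r=1/m$ and $(p,q)$ is $1/m$ times the weights of $(x,y)$. We use three operations.

\smallskip
(A) {\em Levi restriction.} The singular points of the face correspond to the components of $\Phi_{>r}$
in the current root system. Restriction gives an oper at the scale $r$ for each of them. The component of
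$\la_k$ orthogonal to these has order at least $r+k(1-r)\geqslant1$.

\smallskip
(B) {\em Change of realization.} Replacing one realization by another changes $\la_1,\dots,\la_k$ only by
$O(s)$. Indeed, after rescaling, the correction in Lemma~\ref{lem:uni} is $s^r\cdot\hbar s^{1-r}$ times a
differential polynomial in $s^{-r}\la$ with bounded coefficients. Up to $\hbar^k$ it involves only
$s^{-r}\la_j$ with $j<k$, and these are bounded. In particular, we may make a substitution
\begin{equation}\label{sub}
x\mapsto x+c_1s^p,\qquad y\mapsto y+c_2s^q+c_3s^{q-p}x
\end{equation}
whenever it has the form \eqref{aff} for $F^{\rm tw}$. This is so if the exponents which actually occur
satisfy
\begin{equation}\label{adm}
p\in\{p_0-1,p_0\},\qquad q\in\{q_0-1,q_0\},\qquad q-p=q_0-p_0 .
\end{equation}

\smallskip
(C) {\em Change of scale.} Suppose that the face is semi-quasi-homogeneous at the origin, with principal
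part $F^0$ and weights $(a_x,a_y)$ normalized as in the table. Move $(p,q,r)$ in the direction
$(a_x,a_y,1)$. The face becomes $F^0$ and stays so until, at some $r'\leqslant1$, it becomes $F^0$ plus
terms of lower weight. Choose a realization at $F^0$, in the space of all polynomials of bounded degree,
which is homogeneous for these weights. It extends by homogeneity to both end faces, because $F^0$ is a
limit of their $\CC^*$-orbits. It gives the same oper at both scales.

\smallskip
Call a component {\em small} if it has type $A_1$ or $A_2$, and {\em large} otherwise.

\begin{lem}\label{lem:small}
If a small component of $\Phi_{>r}$ is reached by these operations, then the projection of $\la_k$ to it
is $O(s)$.
\end{lem}

\begin{proof}
Let $h_2$ and, for $A_2$, $h_3$ be the elementary symmetric invariants of the component. Take the
coefficient of $\hbar^k$ in the Miura equations. By \eqref{est} and the induction hypothesis,
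$dh_2(\la_k)=O(s^2)$. This settles $A_1$.

For $A_2$ let the positive roots have orders $r',r',r''$, where $r<r'\leqslant r''\leqslant1$. In the same
way $dh_3(\la_k)$ is $O(s^{2+r'})$ for $k\geqslant3$, and $O(s^{2+r})$ for $k=2$. If $\xi_1,\xi_2,\xi_3$ are
the coordinates of $\la_0$, then the $a$-th coordinate of $\la_k$ is
\[
\big(dh_3(\la_k)-\xi_a\,dh_2(\la_k)\big)\Big/\prod_{b\ne a}(\xi_a-\xi_b).
\]
The denominator has order at most $r'+r''$. This proves the claim unless $k=2$ and $r''=1$. In that case it
shows that the projection of $\la_2$ has positive order.

The oper $Q(\chi(\la_0))$ is $\tau$-invariant, so \eqref{la1} and \eqref{ric} give $\tau\la_2=w\la_2+O(s)$. A
root with $r_\al=1$ is $w$-invariant; in the folded case this holds on the folded Cartan subalgebra, which
contains $\la_2$. For such a root of our component, $\al(\la_2)$ therefore has no terms of order between $0$
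and $1$, and it is $O(s)$. This suffices if $r'=1$. If $r'\leqslant1/2$, the remaining coordinate has a
denominator of order $2r'\leqslant1$, and so it is $O(s)$ too.
\end{proof}

In type $G_2$ take $Q={\rm id}$. At the initial scale, operation (A) leaves at most a component $A_1$, and the
lemma applies.

In the other types we follow the large component. Suppose that the face has just one large singular point. Move
it to the origin. If its tangent cone has a multiple line other than $x=0$, make this line $y=0$. This is a
substitution \eqref{sub}. The face is semi-invariant under $(x,y)\mapsto(e^{2\pi ip}x,e^{2\pi iq}y)$, so only
integer exponents occur in the substitution. Thus $F$ keeps integer powers of $s$. Then apply (C) and (A), and
repeat. A step which does not shrink the root system needs a nontrivial substitution, and hence an integer
exponent. So the process is finite. At $r=1$ the face is nonsingular.

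If $w$ is a signed permutation, then $\Phi_{>r}$ consists of the subsystem on the coordinates of order $>r$ and
of copies of $A_1$. Indeed, different cycles have independent leading terms. Within a cycle, the leading term of
a coordinate agrees up to sign with at most one other. So in the classical types the large singular point is
always at the origin, with the principal part shown in the table. No substitutions are needed, and the proof is
complete with $p_0=q_0=0$.

\begin{lem}\label{lem:table}
In types $E_6,E_7,E_8,F_4$ one can choose $(p_0,q_0)$, depending only on $w$, so that the following holds at
every step. There is at most one large singular point, and the substitution satisfies \eqref{adm}. The new face
is semi-quasi-homogeneous at the origin, except possibly for a point of type $A_5$ at the scale
$(p_0-\frac12,q_0-1,\frac12)$.
\end{lem}

\begin{proof}
The table lists all cases with a large component. It gives the first large component and those which may follow
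it. The exceptional point is written $A_5^*$.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\text{type}&m&\text{first}&\text{later}&(p_0,q_0)&p&q&q-p\\ \hline
E_8&2&E_7,D_6,D_4&&(4,6)&[3,5)&[5,7)&[2,3)\\
&3&E_6&D_4,A_3,A_5^*&(3,5)&[2,4)&[4,5)&(1,2)\\
&4&D_6^\dagger,D_4&D_5,D_4,A_3&(3,4)&(1,3)&(2,5)&(0,2)\\
&5&A_4&A_3&(2,3)&(1,2)&[2,4)&(0,2)\\
&6&E_6^\dagger,D_4&D_4,A_3&(2,3)&[1,3)&[2,4)&(0,2)\\
&8,12&D_4&A_3&(2,3)&(0,3)&(1,3)&(0,1)\\
&10&A_4^\dagger&A_3&(1,2)&(0,2)&[1,3)&(0,2)\\ \hline
E_7&2&D_6,D_4&&(3,4)&[2,3)&[3,5)&[1,2)\\
&3&A_5&A_4,A_3&(2,3)&(1,2)&[2,4)&(0,2)\\
&4,6&D_4&A_3&(2,3)&(0,3)&(1,3)&(0,1)\\
&6&A_5^\dagger&A_3&(1,2)&(0,2)&[1,3)&(0,2)\\ \hline
E_6,F_4&2&D_4,A_3,A_5^*&&(2,3)&(1,3)&[2,3)&(0,1)\\
&4&A_3&&(1,2)&(0,2)&[1,3)&(0,1)
\end{array}
\]

{\em First components.} For $m=2,3,4$ the system $\Phi_{>1/m}$ consists of the roots fixed by $w$, $w^2$, $w^6$,
respectively. In type $E$ an involution is a product of orthogonal reflections, and an element of order three is
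a product of Coxeter elements of orthogonal subsystems $A_2$ \cite{C}. For $m=4$ the number of reflections is
even. The successive orthogonal complements of roots which have a large component are
\[
E_8\supset E_7\supset D_6\supset D_4+A_1\supset D_4,\qquad E_6\supset A_5\supset A_3 .
\]
For complements of subsystems $A_2$ they are $E_8\supset E_6$ and $E_7\supset A_5$.

For $m\geqslant5$ the first face contains only those lower monomials whose coefficients have degree divisible by
$m$. In $E_8$ it is $x^5+f(y)$ for $m=5,10$, and $y^3+f(x)$ for $m=6,12$, with $f$ odd if $m=12$. For $m=8$ it
is $x^5+y^3+ax^2y+bx$; its singular points off the origin come in fours and so are small. For $m=6$ the face is
$f(y)+(y+a)x^3$ in $E_7$, and $y^3+f(x)$ with $f$ even in $E_6$. In all remaining cases the principal part is
deformed by just one of $1,x,y,x^2,xy$, which gives only nodes and cusps.

In $F_4$ the Levi subsystems $B_3,C_3,B_2$ unfold to $D_4,A_5,A_3$. For $m=3$ the face is $y^3+f(x)$ with $f$
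even, and for $m=4$ it is $x^4+f(y)$. This gives the third column.

{\em Later components.} The root system changes only at $r=1/m'$ with $m'<m$. For $r<1$ the rank can drop by one
only at $r=1/2$, and then $w$ acts on the component as a reflection. On the components marked $\dagger$ the element
$w$ is an outer automorphism. Otherwise a simply laced Weyl group of rank two would contain an element of order
$4$ or $6$, or one of rank four would contain an element of order $10$. So these components shrink at some
$r\leqslant1/2$. An outer automorphism of $A_5$ is not a reflection, so $A_4$ does not follow $A_5^\dagger$. For
$D_6$ use the remark on signed permutations. The large systems fixed by inner involutions of $E_6$ are $A_5$ and
$A_3$, and for outer involutions only $D_4$ occurs. Finally, the face of $E_6^\dagger$ is $x^4+f(y)$ at $r=1/4$, and
$y^3+f(x)$ with $f$ even at $r=1/3$. A change at $r=1/5$ would leave rank at most two. This gives the fourth column.

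{\em Ranges.} The point $(p,q)$ starts at $1/m$ times the weights of the ambient type. Its velocity is the pair of
weights of the current component. The only monomial of $F$ of degree $\geqslant3$ in $y$ is $y^3$. Hence $x=0$ can
be a multiple tangent only for $A_3$, with principal part $x^2+xy^2$ and velocity $(2,1)$. This requires that $y^3$
be absent from the face, and it happens only after $D_6^\dagger$.

As long as all components met so far are $E_7$, $E_6$ or $D_4$, the face contains $y^3$ and no terms $x^iy^2$. Then
the singular point lies on $y=0$ and no substitution in $y$ is needed. The last three columns bound $p$ for
$1/m\leqslant r<1$, and $q$ and $q-p$ after this initial part of the path. A path which reaches $A_5^*$ is stopped
there. The bounds are obtained by integrating the velocities. For example, $D_6^\dagger$ starts at
$(\frac32,\frac52)$. Its velocity is at most $(2,4)$ up to $r=\frac12$ and at most $(2,3)$ afterwards, so $p<3$ and
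$q<5$. The slope of $q-p$ lies in $[-1,2]$ and then in $[-1,1]$, so $0<q-p<2$. In every row the integers in the
three ranges satisfy \eqref{adm}.

{\em Principal parts.} Once the point and its tangent line are in position, a singularity of type
$A_3,D_4,D_5,D_6,E_6$ or $E_7$ is semi-quasi-homogeneous in the given coordinates. For $A_4$ and $A_5$ we also need
the monomial $x^2y$ to be absent. It can occur together with $y^2$ only if $q-2p$ is an integer. On all segments of
type $A_4$ or $A_5$ other than $A_5^*$ we have $-\frac23\leqslant q-2p<0$.
\end{proof}

It remains to treat $A_5^*$. All its roots have $r_\al=1$. After centering, a substitution
$y\mapsto y-\kappa s^{q_0-2p_0}x^2$ makes the face semi-quasi-homogeneous. The path with velocity $(1,3)$ then ends at
the scale $(p_0,q_0+\frac12,1)$. On the way only substitutions in $y$ with $q=q_0$ or $q-p=q_0-p_0$ can occur. They
commute with the quadratic substitution and are bounded at $r=\frac12$, so by (B) we may make them first.

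For $F^{\rm tw}$ the quadratic substitution is that of Lemma~\ref{lem:quad}. Let $\wt F$ be the result. By boundedness
at the two scales, the coefficient of $x^iy^j$ in $\wt F$ has order at least
\[
\max\big(-4+\tfrac i2+j,\ -1-\tfrac j2\big).
\]
This order is an integer, so $\wt F=Cz^2y^2+O(z)$. Replace $\wt F$ by $F^\sharp$ and shift $y$ by the constant
$-c'\hbar^2C\kappa$. At the scale $\frac12$ this is a change of realization, covered by (B). The new polynomial is again
$Cz^2y^2+O(z)$, to all orders in $\hbar$, so it is bounded at the scale $1$. Operation (C) takes us to this scale. There
the face is nonsingular, so the Miura lift is $O(s)$. Theorem~\ref{thm:Q} is proved. \qed

\section{Relations in $\Ac_\mu$}\label{sec:rel}

Let $\mu_s\in\h$ be the semisimple part of $\mu$, and let $\lev$ be its centralizer. For nilpotent $\mu$ the element $w$
in the next lemma is given by the Kazhdan--Lusztig map, and the shallowness of generic lifts is known from \cite{Y}.

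\begin{lem}\label{lem:gen}
There are $w\in W_\lev$ and a dense open set $U\subset\mu+s\g[[s]]$, meeting $\mu+s\g$, with the following properties.
Every $\ga\in U$ is conjugate over $\Kc$ to some $\la_0\in\mu_s+\h_w^+$ which is shallow for $\lev$, and
$d\chi_\ga(s\g[[s]])=d\chi_{\la_0}(\h_w^+)$.
\end{lem}

\begin{proof}
Let $U$ be the set where the discriminant has minimal order. By Abhyankar's lemma, $\la_0$ can be chosen regularly on an
\'etale cover of $U$. So $w$ and the orders $r_\al$ are constant. The derivative of $\la_0$ in a direction $\xi$ is the
orthogonal projection $\pi(\xi)$ to the centralizer of $\ga$. Hence $\pi(s\g[[s]])\subset\h_w^+$, and each root $\al$ has
order at least $r_\al$ on this lattice.

Pair series by the constant term of the invariant form. The annihilator of $\pi(s\g[[s]])$ in the centralizer lies in
$\g[[s]]$. Its elements have integral eigenvalues, so they annihilate $\h_w^+$. Therefore $\pi(s\g[[s]])=\h_w^+$, and $\la_0$
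is shallow. Now $\pi(s^2\g[[s]])$ has order $>1\geqslant r_\al$. So the leading coefficient of the discriminant is constant
along $s^2\g[[s]]$, and $U$ meets $\mu+s\g$.
\end{proof}

Let $R=\CC[S_{i,m}\mid m\geqslant1]$, with $\deg S_{i,m}=m$. It is the algebra of functions on the arcs
$H_i(\mu)+\sum S_{i,m}s^m$ in $\h/W$. Let $P_j$ be basic invariants of the simple factors of $\lev$, of degrees $e_j$. The
arcs lift uniquely to $\h/W_\lev$, which defines the coefficients $P_{j,m}\in R$.

Next regard the universal arc as an oper. Take its Levi restriction to $\lev$, and on each simple factor apply the inverse
of the transformation $Q$ attached to $w$. The coefficients of the result are elements $\wh P_{j,m}\in R[\hbar]$. They are
homogeneous of degree $m$, where $\deg\hbar=1$, and $\wh P_{j,m}\equiv P_{j,m}\bmod\hbar$. Let $I$ be the ideal of polynomials
in the $P_{j,m}$ which vanish on $\mu_s+\h_w^+$.

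Consider smooth modules over the critical level extension of $\g((s))$. The currents $X(z)=-\sum_k(Xz^k)z^{-k-1}$ satisfy the
operator product expansions of $V$. So each $a\in V$ gives a field $a(z)$, whose values are Laurent series in $s$. The
coefficients of the $S_i(z)$ are central and invariant under the loop group. We use associativity in the following form
\cite{FB}. For any vector $v$ the series
\begin{equation}\label{assoc}
\prod_{i<j}(z_i-z_j)^2\,X_1(z_1)\cdots X_p(z_p)\,v
\end{equation}
has bounded poles in each $z_i^{-1}$. Its Taylor expansion at $z_i=z+t_i$ is
$\prod(t_i-t_j)^2\,\big(X_1(t_1)\cdots X_p(t_p)|0\rangle\big)(z)\,v$.

Let $M$ be the module generated by a vector $1$ with relations $(X(z)-\mu(X))1=O(s)$. It is induced from a character of
$\kk=s\g[[s]]$, which we also denote by $\mu$. We have $M\cong\U_\hbar(\g[z])$, and $M/\hbar M$ is the algebra of functions on
$\mu+s\g[[s]]$. By the normal ordering formula, the projection $\g[z]\to\g$ takes $a(z)1$ to $\varrho_{\mu,-z}(a)$. We let
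$S_{i,m}$ act on smooth modules as the coefficient of $s^m$ in $S_i(z)$.

\begin{thm}\label{thm:rel}
For every $f\in I$ the element $f(\wh P)$ acts by zero on $M$.
\end{thm}

We first prove this for a module adapted to an element $\ga\in U$. Let $G$ be the adjoint group. Write $\ga=\Ad(g)\la_0$, where
$g\in G(\Kc)$ and $g^{-1}\tau(g)$ is a constant element of the normalizer of $\h$; see \cite{KL}. The element $g(z+t)$ of
$G(\Kc[[t]])$ acts on $V\otimes\Kc$ and fixes the center. Let $\wt X(z)$ be the gauge transform of $X(z)$ by $g$. It is the current
of $\Ad(g)X$ plus a constant multiple of $\hbar\langle g^{-1}\di g,X\rangle$. Put
\[
Y_X(z)=\wt X(z)-\la_0(X).
\]
Set $\ell_X=1$ for $X\in\h$, and $\ell_X=(1+r_\al)/2$ for a root vector $X=X_\al$. Here $r_\al=0$ for the roots outside $\lev$.

Give the coefficient of $s^a$ in $Y_X(z)$ the {\em excess} $a-\ell_X$, and give scalars the excess $0$. We have
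$\ell_X+\ell_{X'}-1\leqslant\ell_{[X,X']}$ and $2\ell_{X_\al}-1=r_\al$. So the excess of a commutator is at most the sum of the
excesses. Thus the coefficients of negative excess define a character of an open subalgebra $\kk'\subset\g((s))$. Let $M'$ be the
induced module, with generator $1$. Every product of coefficients with negative total excess kills $1$.

Give the coefficients of the $Y_X(z)$ {\em length} one, and give $\hbar$ length two. Let $M'_L$ be the submodule spanned by products of
length at least $L$ applied to $1$. By the Poincar\'e--Birkhoff--Witt theorem, $\bigcap M'_L=0$. The coefficients of the $S_i(z)$,
together with $\hbar$, generate a commutative algebra $\mathcal B_L$ of operators on $M'/M'_L$. It is local, with nilpotent maximal
ideal.

\begin{lem}\label{lem:ad}
The Miura lift of the oper $(S_i(z))$ over $\mathcal B_L((s^{1/N}))$ is $\la_0+O(s)$.
\end{lem}

\begin{proof}
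In $V\otimes\Kc$ put
\[
y_{X,k}=s^{-\ell_X-k}\big(Xt^{-k-1}-\di^k\la_0(X)/k!\big),\qquad k\geqslant0 .
\]
Let $\Lambda$ be the $\Oc[\hbar]$-span of the monomials in these elements, ordered according to the triangular decomposition. The
inequalities for the $\ell_X$ show that $\Lambda$ is a subalgebra. They also show that it is stable under the operators
\[
D_{X,k}=\hbar^{-1}s^{1+k-\ell_X}\,Xt^k,\qquad k\geqslant0 .
\]
All terms of $Y_{X_1}(z_1)\cdots Y_{X_p}(z_p)1$ have total order at least $\sum\ell_{X_i}$. By \eqref{assoc}, the map
$a\mapsto(ga)(z)1$ therefore takes $\Lambda$ to series of nonnegative order. It respects length if each $y_{X,k}$ has length one.

Expand the universal Miura lift about $\la_0$ as a power series in $\hbar$ and in the differences between the derivatives of $S_i$ and
of $H_i(\la_0)$. This gives an $\h$-valued element $\wh\la$ of the completion of $V\otimes\Kc$ by length. It is fixed by $g$ and killed
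by all $D_{X,k}$. Its Harish-Chandra projection is the variable $\la$ itself. It suffices to show that each homogeneous component $a_L$
of $a=s^{-1}(\wh\la-\la_0)$ has coefficients in $\Lambda$.

The terms of $a$ without root vectors are just the $y_{X,0}$ with $X\in\h$. For the other terms use induction on $L$. The operator
$D_{X_\al,k}$ lowers length by at most one. The part which does lower it is
$\sum_{j\geqslant k}c_j\,\di/\di y_{X_{-\al},j}$, where $c_j\in\Oc$ and $c_k$ is a unit. So the equations $D_{X_\al,k}\,a=0$ and the
induction hypothesis show that all derivatives of $a_L$ in the root variables lie in $\Lambda$. Hence so does $a_L$.
\end{proof}

\begin{lem}\label{lem:kill}
For $f\in I$ the element $f(\wh P)$ acts by zero on $M'$.
\end{lem}

\begin{proof}
Fix a simple factor of $\lev$, and let $\si$ be the corresponding Levi restriction over $\mathcal B_L[[s]]$. Its Miura lift has positive
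order by Lemma~\ref{lem:ad}. It suffices to show that $\si=Q(\chi(\la))$ for a $\mathcal B_L$-point $\la$ of $\h_w^+$ lifting $\la_0$.

Suppose that this holds modulo $\mathfrak m^j$, where $\mathfrak m$ is the maximal ideal. Theorem~\ref{thm:Q} asserts the vanishing of
regular functions on the set of shallow elements. So it applies to $\la$, and the Miura lift of $Q(\chi(\la))$ has positive order too.
Modulo $\mathfrak m^{j+1}$ we have $\si-Q(\chi(\la))=d\chi_{\la_0}(\eta)$, where $\eta$ is the difference of the two lifts. The left hand
side is $\tau$-invariant, so $\tau\eta=w\eta$. Replace $\la$ by $\la+\eta$ and continue.
\end{proof}

To pass from $M'$ to $M$ we use an algebraic form of the delta function of a double coset.

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
The two characters agree on $\kk_0=\kk\cap\kk'$. Indeed, on $\xi\in\kk_0$ they differ by a multiple of the coefficient of $s$ in
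$\langle\di g\,g^{-1},\xi\rangle$. Both $\xi$ and $\Ad(g^{-1})\xi$ have positive order. A Cartan decomposition $g=g_1s^\nu g_2$ with
$g_i\in G(\Oc)$ shows that this series has order $>1$.

Let $K\supset K_0$ be the pro-unipotent groups of $\kk\supset\kk_0$. Choose a polynomial section $k(u)$ of $K\to K/K_0\cong\CC^d$ with
$k(0)=1$. Let the affine algebra act on $E=\CC[u]\otimes M'$ through $\Ad k(u)^{-1}$. Elements of $R[\hbar]$ act only on the second factor.
With $A_i=k^{-1}\di k/\di u_i$, the operators
\[
\nabla_i=\hbar\,\di/\di u_i+A_i-\mu(A_i)
\]
commute with each other and with this action. Let $\delta$ be the class of $1\otimes1$ in $\mathcal N=E/\sum\nabla_iE$.

For $\xi\in\kk$ write $\Ad(k^{-1})\xi=\sum v_iA_i+\xi_0$ with $\xi_0\in\kk_0[u]$. The vector field $\sum v_i\,\di/\di u_i$ comes from a
unipotent action on $\CC^d$, so its divergence is zero. Hence
\[
(\xi-\mu(\xi))(1\otimes1)=\sum\nabla_i(v_i\otimes1),
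\]
and there is a homomorphism $M\to\mathcal N$ with $1\mapsto\delta$.

The space $E/\hbar E$ is the algebra of functions on $\CC^d\times(\ga+\kk'^\perp)$. The $\nabla_i$ act on it by functions which vanish at
$(0,\ga)$. For each $u$ they are affine functions with independent linear parts, so they form a regular sequence. The Koszul complex now
shows that $\mathcal N$ has no $\hbar$-torsion.

Suppose that $f(\wh P)1=\hbar^ja$ in $M$, where $a\notin\hbar M$. By Lemma~\ref{lem:kill}, $f(\wh P)\delta=0$. So the image of $a$ in
$\mathcal N$ is zero. Reducing modulo $\hbar$ and evaluating at $(0,\ga)$, we find that the function $a\bmod\hbar$ vanishes at $\ga$. This
holds for all $\ga\in U$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

Let $\mathcal F$ be the space of arcs with $S_{i,m}=0$ for $m>d_i$, and let $R_0$ be its algebra of functions. The coefficients of the
$\varrho_{\mu,-z}(S_i)$ define a graded homomorphism
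\[
\varrho:R_0[\hbar]\to\U_\hbar(\g).
\]
Its image is $\Ac_\mu$ at $\hbar=1$ and $\overline\Ac_\mu$ at $\hbar=0$. Let $\mathfrak p\subset R_0$ be the kernel at $\hbar=0$. By
Theorem~\ref{thm:rel}, $\varrho(f(\wh P))=0$ for all $f\in I$.

\begin{lem}\label{lem:min}
The ideal $\mathfrak p$ is a minimal prime over $IR_0$.
\end{lem}

\begin{proof}
Let $\mathcal X$ be the zero set of $I$ in the space of arcs, and take $\ga=\mu-s\nu$ with generic $\nu$. By
\cite[Theorem~8.2.2]{GKM}, the image of the set of shallow elements is locally closed and nonsingular, and the map onto it is smooth. So by
Lemma~\ref{lem:gen}, $\chi(\ga)$ lies in $\mathcal X$, and the tangent space there is $d\chi_\ga(s\g[[s]])$. It is enough to show that the
intersection of this space with the tangent space of $\mathcal F$ is $d\chi_\ga(s\g)$. Indeed, the latter has dimension
$\dim R_0/\mathfrak p$.

Regard $\ga$ as a section of $\g\otimes\Oc(1)$ on $\mathbb P^1$. Singular elements have codimension three in $\g$, so $\ga$ is regular away from
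$s=0$. By Kostant's criterion, the map $d\chi_\ga$ on sections vanishing at $s=0$,
\[
\g\otimes\Oc_{\mathbb P^1}\to\bigoplus_i\Oc(d_i-1),
\]
is surjective away from $s=0$. The intersection in question is therefore the space of global sections of the image sheaf. The kernel contains,
with finite colength, the image of $\g\otimes\Oc(-1)$ under ${\rm ad}\,\ga$. So the kernel has no first cohomology, and all global sections of
the image come from $\g$.
\end{proof}

\begin{lem}\label{lem:theta}
There is a graded $\CC[\hbar]$-algebra automorphism $\Theta$ of $R_0[\hbar]$, equal to the identity modulo $\hbar$, such that
$\varrho\,\Theta(IR_0)=0$.
\end{lem}

\begin{proof}
If $\mu$ is nilpotent, then $\lev=\g$. By property $i)$, the transformation $Q$ preserves $\mathcal F$, and we take the automorphism induced by
$Q^{-1}$.

Suppose that $\mu_s\ne0$. We may assume $n\geqslant2$, since otherwise $I=0$. Let $\mathcal E$ be the set of pairs $(j,m)$ with
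$m\leqslant\max(e_j,d_2)$. We prove two claims about the elements $P_{j,m}$ with $(j,m)\in\mathcal E$.

{\em They are part of a system of homogeneous free generators of $R_0$.} It suffices to check that their linear parts are independent. In degree
$m$ this means that, at $\mu_s\in\h/W_\lev$, the span of the $dP_j$ with $(j,m)\in\mathcal E$ meets the span of the $dH_i$ with $d_i<m$ trivially.
For $m>d_2$ this holds because such $H_i$ do not involve any $P_j$ with $e_j\geqslant m$. For $m\leqslant d_2$ only the quadratic invariant can
occur, and its differential is nonzero on the center of $\lev$.

{\em For a suitable choice of the $P_j$, the ideal $I$ is generated by polynomials in them.} It suffices to show that
$s^m\,\di\la/\di P_j$ has positive order at a generic $\la\in\h_w^+$ whenever $(j,m)\notin\mathcal E$. For then the constant vector field
$\di/\di P_{j,m}$ is tangent to $\mathcal X$.

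For a classical factor take the coefficients of $\prod(\xi-\la_i)$ or $\prod(\xi^2-\la_i^2)$, and the Pfaffian in type $D$. Let $\xi_a$ be the
zeros of this polynomial, of orders $\rho_a\leqslant1$. Then $\ord(\xi_a-\xi_b)=\min(\rho_a,\rho_b)$ for all $b\neq a$ with at most one exception,
where the order is at most $1$. It follows that
\[
\ord\big(s^m\,\di\xi_a/\di P_j\big)\geqslant m-1-(e_j-2)\rho_a>0,
\]
and the same bound holds for the Pfaffian.

The other possible factors are $E_6$ and $E_7$. Suppose that the components of a root system have Coxeter numbers at most $h'$ and that all roots
have orders in $[0,\rho]$. Then the inverse Jacobian of the basic invariants has order at least $-(h'-1)\rho$. This follows by induction, on
rescaling and passing to a Levi subsystem. Let $r$ be the least $r_\al$ in our factor, and apply this to $\Phi_{>r}$ after rescaling by $s^r$. We get
\[
\ord\big(s^m\,\di\la/\di P_j\big)\geqslant r(m+1-e_j)+(1-r)(m+1-h').
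\]
For $E_6$ we may take $h'=8$, and $m>d_2\geqslant6$. For $E_7$ we have $m>8$ and may take $h'=10$. Indeed, if $\Phi_{>r}$ has rank six, then $w$ is a
reflection and $\Phi_{>r}=D_6$. So the order is positive in both cases.

Now let $\Theta$ send $P_{j,m}$ to $\wh P_{j,m}$ for $(j,m)\in\mathcal E$ and fix the remaining free generators.
\end{proof}

The algebra $\U_\hbar(\g)$ is a domain, so the kernel of $\varrho\,\Theta:R_0\to\U_\hbar(\g)$ is a prime ideal. It contains $IR_0$ and is contained in
$\mathfrak p$. By Lemma~\ref{lem:min} it equals $\mathfrak p$. Setting $\hbar=1$, we obtain a homomorphism
\[
\theta:\overline\Ac_\mu=R_0/\mathfrak p\to\Ac_\mu .
\]
It is surjective because $\Theta$ is an automorphism. Since $\varrho\,\Theta$ is graded and $\Theta\equiv{\rm id}\bmod\hbar$, every nonzero homogeneous
$f$ is the symbol of $\theta(f)$. Hence $\theta$ is injective and $\gr\Ac_\mu=\overline\Ac_\mu$. The Main Theorem is proved. \qed

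\medskip

As a consequence, questions about generators of $\Ac_\mu$ reduce to the classical algebra. Write $S_{i,m}$ also for the image of this element in
$\U(\g)$.

\begin{cor}
If some of the polynomials $H_{i,m}$ generate $\overline\Ac_\mu$, then the corresponding elements $S_{i,m}$ generate $\Ac_\mu$. If these polynomials are
algebraically independent, then so are the corresponding $S_{i,m}$. The algebra $\Ac_\mu$ is a polynomial algebra if and only if $\overline\Ac_\mu$ is
one. \qed
\end{cor}

In type $A$ this applies to the generators indexed by skew diagrams in \cite{FM}.

\end{document}
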